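# Caffarelli's regularity theory for entropic optimal transport, uniformly in the regularisation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hölder, Sobolev and Schauder estimates for quadratic optimal transport hold for its entropic regularisation, at all scales and with constants independent of the regularisation parameter $\varepsilon$. On arbitrary convex bodies we obtain global $C^{1,\alpha}$ estimates for doubling marginals, global $W^{2,1+\delta}$ estimates for densities bounded above and below, and interior $W^{2,p}$ estimates for continuous densities. We prove a local Schauder theorem of every order, which gives smooth convergence to the Brenier map and the optimal interior rate $O(\varepsilon)$. We also prove a Jörgens–Calabi–Pogorelov theorem for the Schrödinger system.

## 1. Introduction

Let $\mu,\nu$ be Radon measures on $\mathbb R^d$ and let $\varepsilon>0$. A *Schrödinger pair* consists of finite functions $u,v$ on $\mathbb R^d$ with

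$$
e^{u(x)/\varepsilon}=\int e^{(x\cdot y-v(y))/\varepsilon}d\nu(y),\qquad e^{v(y)/\varepsilon}=\int e^{(x\cdot y-u(x))/\varepsilon}d\mu(x).\tag{1}
$$

Both functions are smooth and convex, and $\pi=e^{(x\cdot y-u-v)/\varepsilon}\mu\otimes\nu$ has marginals $\mu,\nu$. For compactly supported probability measures, a pair $(u_\varepsilon,v_\varepsilon)$ exists and is unique up to an additive constant. In that case $\pi$ minimises $\int\frac12|x-y|^2d\pi+\varepsilon H(\pi|\mu\otimes\nu)$ among couplings.

We write $T_\varepsilon=\nabla u_\varepsilon$ for the entropic map and $T_0=\nabla u_0$ for the Brenier map. The question is whether the regularity theory of $u_0$ holds for $u_\varepsilon$, uniformly as $\varepsilon\to0$.

### Previous results

For $\varepsilon=0$, the $C^{1,\alpha}$, $W^{2,p}$ and $C^{2,\alpha}$ theories are due to Caffarelli [C1–C4]. Doubling marginals are treated in [JS], and $W^{2,1+\delta}$ estimates in [DF, DFS, Sch, SY].

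For $\varepsilon>0$, the following is known.

* Gvalani and Koch [GK1] proved a Campanato-type estimate down to the entropic length $\sqrt\varepsilon$. They then obtained uniform interior Hessian bounds for Hölder densities when $T_0$ is bi-$C^{1,\alpha}$ [GK2]. Cheng, Koch and Xiao [CKX] extended these bounds to the boundary of $C^{1,\alpha}$ domains.
* Baasandorj, Di Marino and Gerolin [BDG] derived a uniform $C^{1,\beta}$ estimate from Caffarelli's interior theorem for the limit problem.
* Global bounds hold under convexity assumptions on the log-densities [CP, GS].
* Rates of convergence appear in [MS, LR]. Mulcahy and Pal [MP] found the first-order correction to $T_\varepsilon$ in $L^2$ for smooth strongly log-concave marginals.

To my knowledge, no general uniform estimate beyond a Hessian bound was known, even for smooth densities. Nor were boundary or higher-integrability estimates known for rough data.

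### Results

Let $\mu$ have as its support a convex body $X$, that is, a compact convex set with nonempty interior. We call $\mu$ *$\kappa$-doubling* if

$$
\mu(S)\le\kappa\,\mu\big(\tfrac12(S+z)\big)\quad\text{for all compact convex }S\subset X\text{ and all }z\in S.
$$

Examples are densities bounded above and below, and densities comparable to $\operatorname{dist}(\cdot,\partial X)^a$ with $a\ge0$. Put

$$
\mathcal B(x',x)=\mathcal B_u(x',x)=u(x')-u(x)-\nabla u(x)\cdot(x'-x).
$$

**Theorem 1 (global Hölder estimate).** *Let $\mu,\nu$ be $\kappa$-doubling probability measures on convex bodies $X,Y$. There is $K=K(d,\kappa)$ such that, for all $\varepsilon>0$ and $x,x',x''\in X$,*

$$
\mathcal B(x,x')\le K\mathcal B(x',x),\qquad \mathcal B(x,x'')\le K\big(\mathcal B(x,x')+\mathcal B(x',x'')\big).\tag{2}
$$

*Moreover, with $\beta=\beta(d,\kappa)>0$ and $C=C(d,\kappa,X,Y)$,*

$$
|T_\varepsilon x-T_\varepsilon x'|\le C|x-x'|^{1/K},\qquad \sup_X|T_\varepsilon-T_0|\le C\varepsilon^\beta .
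$$

From now on $f,g$ denote the densities of $\mu,\nu$.

**Theorem 2 (Sobolev estimates).** *In Theorem 1, suppose $\Lambda^{-1}\le f,g\le\Lambda$ on $X,Y$.*

*(a) There is $\delta=\delta(d,\Lambda)>0$ such that $\|D^2u_\varepsilon\|_{L^{1+\delta}(X)}\le C(d,\Lambda,X,Y)$ for all $\varepsilon>0$.*

*(b) If $f,g$ are continuous in the interiors of $X,Y$, then $\sup_{\varepsilon>0}\|D^2u_\varepsilon\|_{L^p(X')}<\infty$ for all $p<\infty$ and $X'\Subset\operatorname{int}X$.*

The next theorem is local and needs no convexity of the supports. Its smallness condition is of the type used in [GK1].

**Theorem 3 (Schauder estimates of every order).** *Let $s\in(0,\infty)\setminus\mathbb N$ and $\Lambda\ge1$. There are $\delta_0,C>0$, depending only on $d,s,\Lambda$, with the following property. If a Schrödinger pair satisfies $0\le f,g\le\Lambda$ on $\mathbb R^d$ and*

$$
\varepsilon+\int_{B_1\times\mathbb R^d}|x-y|^2d\pi+\|f-1\|_{C^s(B_1)}+\|g-1\|_{C^s(B_1)}\le\delta_0,
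$$

*then $\frac12I\le D^2u\le2I$ in $B_{1/2}$ and $\|D^2u\|_{C^s(B_{1/2})}\le C$.*

**Corollary 4.** *Let $f,g$ be probability densities that vanish outside bounded open sets $\Omega,\Omega'$. Suppose that on these sets they are of class $C^s_{\rm loc}$, with $s\notin\mathbb N$, and are bounded above and below by positive constants.*

*(a) There is an open set $\Omega_0\subset\Omega$ of full measure such that $(T_\varepsilon)_{0<\varepsilon\le1}$ is bounded in $C^{1+s}_{\rm loc}(\Omega_0)$, and $T_\varepsilon\to T_0$ in $C^{1+s'}_{\rm loc}(\Omega_0)$ for every $s'<s$.*

*(b) If $\Omega,\Omega'$ are convex, one can take $\Omega_0=\Omega$.*

*(c) If $\Omega,\Omega'$ are smooth and uniformly convex, and $f,g$ are smooth up to the boundary, then*

$$
\|T_\varepsilon-T_0\|_{C^k(X')}\le C_{k,X'}\,\varepsilon\qquad\text{for all }k\ge0,\ X'\Subset\Omega,\ \varepsilon\le1.
$$

*This rate cannot in general be improved.*

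**Theorem 5 (Liouville theorem).** *Let $U,V:\mathbb R^d\to\mathbb R$ be measurable. Suppose both marginals of $e^{x\cdot y-U(x)-V(y)}dx\,dy$ are Lebesgue measure. Then $U,V$ agree almost everywhere with convex quadratic polynomials, $D^2V=(D^2U)^{-1}$, and $\det D^2U=1$.*

The Schauder estimates cannot extend to the boundary. Take $\mu=\nu$ uniform on $[0,1]$, so that $u_\varepsilon=v_\varepsilon$ after normalisation. A uniform $C^{2+s}([0,1])$ bound would force $u_\varepsilon''\to1$ uniformly. Since $v_\varepsilon'\ge0$, the law of $y$ given $x=0$ would then be asymptotically a Gaussian tail, of variance at most $(1-2/\pi+o(1))\varepsilon$. But this variance equals $\varepsilon u_\varepsilon''(0)$.

### Conventions

We write $a\approx b$ for $ca\le b\le Ca$, and $\langle w\rangle_S$ for the Lebesgue average of $w$ over $S$. The notation $O(\varepsilon^\infty)$ means $O(\varepsilon^N)$ for every $N$. For convex functions, pointwise or $L^2$ convergence implies locally uniform convergence. The gradients then converge almost everywhere, and locally uniformly if the limit is $C^1$.

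Let $\pi_x$ and $\pi^y$ be the conditional laws of $\pi$ given $x$ and given $y$. By (1),

$$
\log\int e^{\xi\cdot(y-\nabla u(x))/\sqrt\varepsilon}d\pi_x(y)=\varepsilon^{-1}\mathcal B(x+\sqrt\varepsilon\xi,x).
$$

So $\pi_x$ has mean $\nabla u(x)$, covariance $\varepsilon D^2u(x)$ and third central moment $\varepsilon^2D^3u(x)$. If $|D^2u|\le C$ on $B_{\sqrt\varepsilon}(x)$, the same formula bounds an exponential moment, and therefore

$$
\int|y-\nabla u(x)|^jd\pi_x\le C_j\varepsilon^{j/2},\qquad |D^ju(x)|\le C_j\varepsilon^{1-j/2}\qquad(j\ge2).\tag{3}
$$

*Rescaling by $(x_0,y_0,L,h)$*, with $L\in GL_d$ and $h>0$, means substituting $x=x_0+L\xi$ and $y=y_0+hL^{-T}\zeta$. The function $h^{-1}(u(x)-y_0\cdot L\xi)$, plus any constant, is then the first member of a Schrödinger pair with parameter $\varepsilon/h$. The new densities are $m|\det L|f(x)$ and $mh^d|\det L|^{-1}g(y)$, where $m>0$ is arbitrary.

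## 2. A four-point inequality

In §§2–3, $\mu$ and $\nu$ are $\kappa$-doubling on convex bodies $X,Y$. Up to and including (10), we also allow $X=Y=\mathbb R^d$ with Lebesgue measure. In that case (1) shows that $u,v$ are superlinear, so all sublevel sets below are compact.

**Lemma 6.** *Let $\ell\ge0$ be affine on a compact convex set $S\subset X$, with maximum $m>0$. Then $\mu(S\cap\{\ell\le4^{-j}m\})\le(1-1/\kappa)^j\mu(S)$ for all $j\in\mathbb N$.*

*Proof.* Let $S_t=S\cap\{\ell\le t\}$ for $0<t\le m$. If $S_t$ is nonempty, it contains a point $z$ with $\ell(z)=t$. Then $\frac12(S_t+z)\subset S_t\setminus S_{t/4}$, so $\mu(S_{t/4})\le(1-1/\kappa)\mu(S_t)$. ∎

The next statement uses only a positive fraction of the mass of a coupling. This is why it survives regularisation.

**Proposition 7.** *Let $\Gamma(x,y)=\varphi(x)+\psi(y)-x\cdot y\ge0$ on $X\times Y$, with $\varphi,\psi$ continuous and convex. Assume $\Gamma$ has compact sublevel sets in each variable. Suppose some coupling of $\mu$ and $\nu$, restricted to $\{\Gamma\le h_0\}$, has marginals at least $\theta\mu$ and $\theta\nu$, where $\theta>0$. Then, for all $x_0,x_1\in X$ and $y_0,y_1\in Y$,*

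$$
\Gamma(x_1,y_1)\le C(\kappa,\theta)\big[\Gamma(x_1,y_0)+\Gamma(x_0,y_0)+\Gamma(x_0,y_1)+h_0\big].\tag{4}
$$

*Proof.* Let $h$ exceed the bracket. Set $S_t=\{\Gamma(\cdot,y_0)\le th\}\subset X$ and $S_t^*=\{\Gamma(x_0,\cdot)\le th\}\subset Y$. For $t\ge1$ these convex sets have finite positive measure. We use the identity

$$
(x-x_0)\cdot(y-y_0)=\Gamma(x,y_0)+\Gamma(x_0,y)-\Gamma(x_0,y_0)-\Gamma(x,y).\tag{5}
$$

Let $x=\frac12(x_0+x')$ with $x'\in S_t$, and suppose $\Gamma(x,y)\le h$. Applying (5) to $x$ and to $x'$ gives

$$
\Gamma(x_0,y)=2\Gamma(x,y)-\Gamma(x',y)-2\Gamma(x,y_0)+\Gamma(x',y_0)+\Gamma(x_0,y_0)\le(t+3)h.
$$

Thus $y\in S^*_{t+3}$. Doubling, the hypothesis on the coupling, and symmetry give

$$
\theta\mu(S_t)\le\kappa\nu(S^*_{t+3}),\qquad\theta\nu(S_t^*)\le\kappa\mu(S_{t+3})\qquad(t\ge1).\tag{6}
$$

Since $x_0+\frac18(S_8-x_0)\subset S_2$, it follows that $\mu(S_2)\ge\theta\kappa^{-4}\nu(S_5^*)$.

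Consider $b(x,y)=7h-(x-x_0)\cdot(y-y_0)$, which is affine in each variable. By (5), $b\ge0$ on $S_2\times S_5^*$, and $b\le9h$ wherever $\Gamma\le h$.

Let $E=\frac12x_0+\frac14x_1+\frac14S_2$, so that $\mu(E)\ge\kappa^{-2}\mu(S_2)$. If $x\in E$ and $\Gamma(x,y)\le h$, then $y\in S_5^*$ by the computation above. Nonnegativity of $b$ then gives $b(x_1,y)\le4b(x,y)\le36h$. Hence

$$
\nu\{y\in S_5^*:b(x_1,y)\le36h\}\ge\theta\mu(E)\ge\theta^2\kappa^{-6}\nu(S_5^*).
$$

Lemma 6 implies $\max_{S_5^*}b(x_1,\cdot)\le Ch$. In particular $-(x_1-x_0)\cdot(y_1-y_0)\le Ch$, and (5) gives (4). ∎

Write $\operatorname{wid}_e(S)=\max_{x,x'\in S}e\cdot(x-x')$.

**Lemma 8.** *Let $\rho=e^{-\Phi}\mu$ be a probability measure, where $\Phi$ is convex on $\mathbb R^d$ and has compact sublevel sets in $X$. Let $S=\{x\in X:\Phi\le\min_X\Phi+1\}$. With constants depending only on $d,\kappa$:*

*(a) $\int(\Phi-\min_X\Phi)\,d\rho\le C$.*

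*(b) $\operatorname{Var}_\rho(e\cdot x)\approx\operatorname{wid}_e(S)^2$ for all $e$.*

*(c) There is $E\subset S$ with $\rho(E)\ge c$ such that every closed half-space meeting $E$ has $\rho$-measure at least $c$.*

*Proof.* Let $z$ minimise $\Phi$ on $X$. For $t\ge1$, the set $\{\Phi\le\min_X\Phi+t\}\cap X$ lies in $z+t(S-z)$. By doubling, its $\mu$-measure is at most $\kappa t^{\log_2\kappa}\mu(S)$. Summing over integer $t$ gives $\rho\approx\mu/\mu(S)$ on $S$, statement (a), and the upper bound in (b).

By John's lemma and affine invariance we may assume $B_1\subset S\subset B_d$. A ball $B_{1/4}(z')\subset B_1$ contains $z'+2^{-j}(S-z')$ once $2^j>8d$. So it has $\rho$-measure at least $c$. This gives the lower bound in (b), and (c) with $E=B_{1/2}$. ∎

## 3. Proof of Theorem 1

Write $T=\nabla u$ and define

$$
\Gamma(x,y)=u(x)+\max_{x'\in X}\big(x'\cdot y-u(x')\big)-x\cdot y,\qquad
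\Gamma'(x,y)=\max_{y'\in Y}\big(x\cdot y'-v(y')\big)+v(y)-x\cdot y.
$$

Then $\Gamma(x',Tx)=\mathcal B(x',x)$ for $x,x'\in X$. Also $\pi^y\propto e^{-\Gamma(\cdot,y)/\varepsilon}\mu$ and $\pi_x\propto e^{-\Gamma'(x,\cdot)/\varepsilon}\nu$.

**Step 1: the four-point inequality applies.** Lemma 8 gives $\pi^y\{\Gamma(\cdot,y)\le\varepsilon\}\ge c$. Next apply Lemma 8(c) to $\pi_x$, and let $y\in E$. For every $x'$,

$$
u(x')-u(x)=\varepsilon\log\int e^{(x'-x)\cdot y'/\varepsilon}d\pi_x(y')\ge(x'-x)\cdot y-C\varepsilon.
$$

So $\Gamma(x,y)\le C\varepsilon$, and $\pi_x\{\Gamma(x,\cdot)\le C\varepsilon\}\ge c$. Thus (4) holds for $\Gamma$ with $h_0=C\varepsilon$. By symmetry it holds for $\Gamma'$.

**Step 2: the Hessian is comparable to the shape of a section.** Lemma 8(a) and Jensen's inequality give $\Gamma(\nabla v(y),y)\le C\varepsilon$, while $\Gamma(x,Tx)=0$. Take $x_0=\nabla v(y)$ and $y_0=Tx$. Then (5) and (4) give

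$$
\Gamma(x,y)+\Gamma(x_0,y_0)=-(x-x_0)\cdot(y-y_0)+O(\varepsilon),\qquad\Gamma(x_0,y_0)\le C(\Gamma(x,y)+\varepsilon).
$$

Hence $\Gamma(x,y)+\varepsilon\approx|(x-\nabla v(y))\cdot(y-\nabla u(x))|+\varepsilon$. The right side is symmetric in the two marginals, so $\Gamma+\varepsilon\approx\Gamma'+\varepsilon$.

For $x\in X$ define the convex *sections*

$$
S_h(x)=\{x'\in X:\mathcal B(x',x)\le h\},\qquad S_h^*(x)=\{y\in Y:\Gamma(x,y)\le h\}.
$$

Multiplying the height of a section by $t\ge1$ multiplies its widths by at most $t$. The same holds for the sublevel sets of $\Gamma'(x,\cdot)$. Lemma 8(b), applied to $\pi_x$, therefore gives

$$
\varepsilon\,\partial_{ee}u(x)\approx\operatorname{wid}_e(S^*_\varepsilon(x))^2.\tag{7}
$$

**Step 3: proof of (2).** Two special cases of (4) are

$$
\mathcal B(x,x')\le C(\mathcal B(x',x)+\varepsilon),\qquad\mathcal B(x,x'')\le C(\mathcal B(x,x')+\mathcal B(x',x'')+\varepsilon).\tag{8}
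$$

If $x'\in S_{H\varepsilon}(x)$, then (4) and (8) give $S^*_\varepsilon(x)\subset S^*_{C_H\varepsilon}(x')$, and the same with $x,x'$ exchanged. By (7),

$$
C_H^{-1}D^2u(x)\le D^2u\le C_HD^2u(x)\quad\text{on }S_{H\varepsilon}(x).\tag{9}
$$

If the $\mathcal B$-terms on the right of an inequality in (8) sum to at least $\varepsilon$, they absorb the term $\varepsilon$. Otherwise all the points involved lie in one section of height $C\varepsilon$. There, by (9), $\mathcal B$ is comparable to the square of a fixed Euclidean distance. This proves (2).

The passage from (2) to growth bounds is standard; see [FM]. Let $x_t=x+t(x'-x)$ and $b(t)=\mathcal B(x_t,x)$. Then $tb'-b=\mathcal B(x,x_t)\in[b/K,Kb]$, so

$$
t^{1+K}\mathcal B(x',x)\le\mathcal B(x_t,x)\le t^{1+1/K}\mathcal B(x',x)\qquad(0\le t\le1).\tag{10}
$$

**Step 4: the Hölder estimate.** Constants may now depend on $X,Y$. Fix $B_r(z)\subset X$. By (10), $0\le\mathcal B(\cdot,x)\le Ct^{1+1/K}$ on $X_t(x):=x+t(X-x)$. This set contains $B_{tr}(x+t(z-x))$. By convexity, $|T-Tx|\le Ct^{1/K}$ on the concentric ball of half the radius.

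If $t=2|x-x'|/r\le1$, the half-balls belonging to $x$ and $x'$ intersect. Hence $|Tx-Tx'|\le C|x-x'|^{1/K}$. For $|x-x'|>r/2$ this follows from boundedness of $Y$.

**Step 5: the rate.** For $x'\in X_t(x)$ and $y\in Y$, (4) and (5) give

$$
|(x'-x)\cdot(y-Tx)|\le C\big(t^{1+1/K}+\Gamma(x,y)+\varepsilon\big).
$$

Maximise over $x'$ and then optimise in $t$. This yields $|y-Tx|^{1+K}\le C(\Gamma(x,y)+\varepsilon)$. Also $\int\Gamma\,d\pi\le C\varepsilon$ by Lemma 8(a).

Along a subsequence $\varepsilon\to0$, the normalised $u_\varepsilon$ converge in $C^1(X)$ to some $u_0$, and $\Gamma\to\Gamma_0$ uniformly. With $T_0=\nabla u_0$ we get $|y-T_0x|^{1+K}\le C\Gamma_0(x,y)$. Any limit of the plans is concentrated on $\{\Gamma_0=0\}$. By duality it is the unique optimal plan $\pi_{\rm opt}$, and it is induced by $T_0$. For every $\varepsilon$,

$$
\int\Gamma_0\,d\pi=\int x\cdot y\,d(\pi_{\rm opt}-\pi)=\int\Gamma\,d(\pi-\pi_{\rm opt})\le C\varepsilon.\tag{11}
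$$

Jensen's inequality gives $\int|T_\varepsilon-T_0|^{1+K}d\mu\le C\varepsilon$.

If $|T_\varepsilon x-T_0x|=\eta$, then $|T_\varepsilon-T_0|\ge\eta/2$ on $X_t(x)$ for $t=c\eta^K$. This set has measure at least $\kappa^{-1}t^{\log_2\kappa}$. Hence $\eta^{1+K+K\log_2\kappa}\le C\varepsilon$. ∎

## 4. Proof of Theorem 2(a)

Constants here depend only on $d,\Lambda$. Let $w=\Delta u$. Following the strategy of [DF, DFS], we first show that every section $S=S_h(x_0)$ with $h\ge\varepsilon$ satisfies

$$
|\{x\in S:D^2u(x)\ge c\langle D^2u\rangle_S\}|\ge\tfrac12|S|.\tag{12}
$$

There is no Monge–Ampère equation to bound $\det D^2u$ from below. We use Minty's parametrisation instead.

By (6) and doubling, $|S_h(x)|\approx|S_h^*(x)|$ for all $x\in X$ and $h\ge\varepsilon$. By (4), the set $S^*=S^*_{Ch}(x_0)$ contains $S^*_\varepsilon(x)$ for every $x\in S$, if $C$ is large. In particular it contains $T(S)$.

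Statement (12) is invariant under $x\mapsto Lx$, $y\mapsto L^{-T}y$ with $|\det L|=1$. By simultaneous diagonalisation, we may assume that the John ellipsoids of $S$ and $S^*$ are axis-parallel and homothetic. Both sets then lie in axis-parallel boxes with sides $a_1,\dots,a_d$, where $\prod a_i\approx|S|$.

Integrating along lines parallel to $e_i$ gives $\langle\partial_{ii}u\rangle_S\le C$. By (7), $\partial_{ii}u\le Ca_i^2/\varepsilon$ on $S$. With $M=\operatorname{diag}(\min\{1,a_i^2/\varepsilon\})$, we obtain

$$
\langle\operatorname{tr}(M^{-1}D^2u)\rangle_S\le C.\tag{13}
$$

The map $x\mapsto x+Tx$ sends $S$ into a box with sides $2a_i$. Cover this box by $N\le C\prod\max\{1,a_i/\sqrt\varepsilon\}$ disjoint cubes of side $\sqrt\varepsilon$. Their preimages partition $S$ into cells. For $x,x'$ in the same cell,

$$
\mathcal B(x',x)\le(x-x')\cdot(Tx-Tx')\le\tfrac14|x+Tx-x'-Tx'|^2\le d\varepsilon.
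$$

The cells of measure at least $|S|/(4N)$ cover three quarters of $S$. For $x$ in such a cell,

$$
|S_\varepsilon^*(x)|\ge c|S_{d\varepsilon}(x)|\ge c\prod\min\{a_i,\sqrt\varepsilon\}.
$$

By (7), $S_\varepsilon^*(x)-Tx\subset C(\varepsilon D^2u(x))^{1/2}B_1$. So $\det D^2u(x)\ge c\det M$ at these points.

By (13), $\operatorname{tr}(M^{-1}D^2u)\le C$ on three quarters of $S$. On the intersection of the two sets, $D^2u\ge cM\ge c'\langle D^2u\rangle_S$. This proves (12).

Now let $t\ge t_0:=\langle w\rangle_X$. If $w(x)>Ct$, then $\langle w\rangle_{S_\varepsilon(x)}>t$ by (9). Sections of large height equal $X$. So we can choose $h(x)\ge\varepsilon$ such that the average of $w$ exceeds $t$ on $S_{h(x)}(x)$, but not on any $S_h(x)$ with $h\ge2h(x)$.

By (2), Vitali's covering argument applies. It gives disjoint sections $S_i=S_{h(x_i)}(x_i)$ whose enlargements $S_{Ch(x_i)}(x_i)$ cover $\{w>Ct\}$. Using (12),

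$$
\int_{\{w>Ct\}}w\le Ct\sum_i|S_i|\le Ct\,|\{w>ct\}|,
$$

where all sets are taken in $X$. Multiply by $\delta t^{\delta-1}$ and integrate over $t>t_0$. For $\delta\le1$ this gives

$$
\int_Xw^{1+\delta}\le Ct_0^\delta\int_Xw+C\delta\int_Xw^{1+\delta}.
$$

The last term is finite and can be absorbed when $\delta$ is small. Finally, $\int_Xw\le\operatorname{diam}(Y)\,\mathcal H^{d-1}(\partial X)$ by the divergence theorem. ∎

## 5. Convergence of Hessians

Write $q_*(x)=|x|^2/2$. The goal of this section is the following statement.

**Proposition 9.** *Let $(u_n,v_n)$ be Schrödinger pairs with $\varepsilon_n\to0$ and $0\le f_n,g_n\le\Lambda$. Suppose $f_n,g_n\to1$ in $C^\alpha(B_1)$ for some $\alpha\in(0,1)$, and $u_n\to q_*$ locally uniformly in $B_1$. Then $D^2u_n\to I$ locally uniformly in $B_1$.*

The proof combines a large-scale iteration, in the spirit of [AL, GO, GK1], with a rigidity theorem at scale $\sqrt\varepsilon$.

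### 5.1 Limits of Schrödinger pairs

We use the Jörgens–Calabi–Pogorelov theorem [F]: a convex Alexandrov solution of $\det D^2U=\text{const}>0$ on $\mathbb R^d$ is a quadratic polynomial.

**Lemma 10.** *Let $(u_n,v_n)$ be Schrödinger pairs with $\varepsilon_n\to\varepsilon_\infty\in[0,\infty)$ and $0\le f_n\le\Lambda$.*

*(a) If $\varepsilon_\infty=0$, and $f_n\to1$ and $u_n\to q_*$ locally uniformly in $B_1$, then $v_n\to q_*$ locally uniformly in $B_1$.*

*For (b) and (c), suppose $0\le g_n/\gamma_n\le\Lambda$ for some constants $\gamma_n>0$. Suppose also that $f_n\to1$, $g_n/\gamma_n\to1$ and $u_n\to U$ locally uniformly in $\mathbb R^d$, with $U$ superlinear.*

*(b) If $\varepsilon_\infty>0$, then $\gamma_n\to\gamma\in(0,\infty)$, and $(u_n,v_n)$ converges in $C^2_{\rm loc}$ to a Schrödinger pair for $dx$ and $\gamma\,dy$.*

*(c) If $\varepsilon_\infty=0$, then $U$ is quadratic and $\gamma_n\to1/\det D^2U$.*

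*Proof.* Suppose convex functions converge uniformly on a closed ball, and the limit is larger on the boundary than at the centre. Then they grow at least linearly outside the ball, uniformly for large $n$. Applied to $u_n(x)-x\cdot y$, this controls the tails in the second equation of (1). Laplace's method then gives (a).

In the same way $v_n\to V$, where $V=\varepsilon_\infty\log\int e^{(x\cdot y-U)/\varepsilon_\infty}dx$ in case (b), and $V$ is the Legendre transform of $U$ in case (c). The function $V$ is finite and superlinear. In case (b), dominated convergence therefore applies to both equations of (1) and to their derivatives. This proves (b).

In case (c), the covariance formula gives, for each ball $B$,

$$
\int_{B\times\mathbb R^d}|y-\nabla u_n(x)|^2d\pi_n\le C_B\varepsilon_n,\qquad\int_{\mathbb R^d\times B}|x-\nabla v_n(y)|^2d\pi_n\le C_B\gamma_n\varepsilon_n.
$$

So, for either marginal, half the mass of $B_1$ is coupled to a fixed ball. Hence $c\le\gamma_n\le C$.

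Along a subsequence with $\gamma_n\to\gamma$, the same estimates give $(\nabla U)_\#dx=\gamma\,dy$. Almost every $y$ is a subgradient of $U$ at exactly one point. Thus $\gamma|\partial U(E)|=|E|$ for Borel sets $E$, which says that $\det D^2U=1/\gamma$ in the Alexandrov sense. So $U$ is quadratic. ∎

### 5.2 Improvement of flatness

**Lemma 11.** *There is $C_0=C_0(d)$ such that, for each $\theta\in(0,\frac18)$ and $\Lambda$, the following holds for all sufficiently small $\delta$. If $0\le f,g\le\Lambda$ and*

$$
\|u-q_*\|_{L^2(B_1)}\le\delta,\qquad\sqrt\varepsilon+\sup_{B_1}(|f-1|+|g-1|)\le\delta^2,
$$

*then there is a quadratic polynomial $q$ with*

$$
\det D^2q=1,\qquad\|q-q_*\|_{L^\infty(B_1)}\le C_0\delta,\qquad\langle|u-q|^2\rangle_{B_\theta}^{1/2}\le C_0\theta^3\delta.
$$

*Proof.* Take any sequence of such pairs with $\delta\to0$. It suffices to prove the conclusion along a subsequence. Put $a=u-q_*$ and $Tx=x+\nabla a(x)$. By convexity and Lemma 10(a), $a\to0$ and $v\to q_*$ in $C^1_{\rm loc}(B_1)$.

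For Lipschitz $\zeta$ supported in $B_{3/4}$, we claim that

$$
\Big|\int_{B_{7/8}}\big(\zeta(Tx)-\zeta(x)\big)dx\Big|\le C\delta^2\operatorname{Lip}\zeta.\tag{14}
$$

Start from $\int\zeta g=\int\zeta(y)\,d\pi$. By Chebyshev's inequality, $\pi(B_{7/8}^c\times B_{3/4})\le C\varepsilon\int_{B_{3/4}}\Delta v\le C\varepsilon$. Also $\int_{B_{7/8}\times\mathbb R^d}|y-Tx|^2d\pi\le C\varepsilon$. Replacing $f$ and $g$ by $1$ gives (14).

Convexity of $u$ gives $a(Tx)-a(x)\ge\frac12|\nabla a(x)|^2$. Let $\chi$ be a cutoff supported in $B_{1/2}$ and equal to $1$ on $B_{1/3}$. Put $\zeta=\chi^2a$ and $\bar\chi=\max\{\chi(x),\chi(Tx)\}$. For a suitable choice of $\bar a\in\{a(x),a(Tx)\}$,

$$
\zeta(Tx)-\zeta(x)=\bar\chi^2\big(a(Tx)-a(x)\big)+\bar a\big(\chi^2(Tx)-\chi^2(x)\big)\ge\tfrac14\bar\chi^2|\nabla a|^2-C\bar a^2.
$$

For $x\in B_{7/8}$, the left side vanishes unless both $x$ and $Tx$ lie in $B_{2/3}$. The integral of $a(Tx)^2$ over that set is at most $C\delta^2$, by (14) applied to $a^2$ times a cutoff. So (14), applied to $\zeta$, gives

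$$
\int_{B_{1/3}}|\nabla a|^2\le C\delta^2.
$$

Along a subsequence, $a/\delta\to\phi$ weakly in $H^1(B_{1/3})$ and strongly in $L^2(B_{1/3})$, with $\|\phi\|_{L^2}\le1$. For $\zeta\in C_c^\infty(B_{1/4})$, Taylor expansion in (14) gives $\int\nabla\zeta\cdot\nabla a=O(\delta^2)$. So $\phi$ is harmonic in $B_{1/4}$. Take

$$
q(x)=\delta\phi(0)+\delta\nabla\phi(0)\cdot x+\tfrac12x\cdot e^{\delta D^2\phi(0)}x.
$$

Its Hessian has determinant $1$. The other two conclusions follow from interior estimates for $\phi$. ∎

### 5.3 Rigidity at the entropic scale

For a probability density $e^{-\Phi}$ with $cI\le D^2\Phi\le CI$, the Cramér–Rao and Brascamp–Lieb inequalities state that

$$
(\mathbb E\,D^2\Phi)^{-1}\le\operatorname{Cov}\le\mathbb E\,[(D^2\Phi)^{-1}].\tag{15}
$$

Their joint use for entropic potentials is due to Chewi and Pooladian [CP]. We use them to build a subsolution for a Markov chain.

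**Lemma 12.** *Let $(U,V)$ be a Schrödinger pair with $\varepsilon=1$ and Lebesgue marginals. If $cI\le D^2U\le CI$ and $U=q_*+o(|x|^2)$ at infinity, then $D^2U\equiv I$.*

*Proof.* Let $A=D^2U$ and $A_*=D^2V$. Define $P\phi(x)=\int\phi\,d\pi_x$ and $P^*\phi(y)=\int\phi\,d\pi^y$. These Markov operators are adjoint in $L^2(\mathbb R^d)$. By (15), $A_*$ also has two-sided bounds, and

$$
A\le P(A_*^{-1}),\quad A^{-1}\le PA_*,\quad A_*\le P^*(A^{-1}),\quad A_*^{-1}\le P^*A.
$$

So the bounded function $w=\operatorname{tr}(A+A^{-1}-2I)\ge0$ satisfies $w\le Qw$, where $Q=PP^*$. We must show that $w=0$.

*The averages of $w$ tend to zero.* By convexity, and by Lemma 10(a) applied to $R^{-2}U(R\,\cdot)$, we have $\nabla U(x)=x+o(|x|)$ and $\nabla V(y)=y+o(|y|)$. Let $0\le\chi\in C_c^\infty$ and $\chi_R=R^{-d}\chi(\cdot/R)$. Integration by parts shows that $\int\chi_R\Delta U$ and $\int\chi_R\Delta V$ both tend to $d\int\chi$.

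The measure $\pi^{Ry}$ has mean $Ry+o(R)$ and bounded variance. So $R^d(P^*\chi_R)(Ry)\to\chi(y)$ pointwise. The integrals agree, so Scheffé's lemma gives $\|P^*\chi_R-\chi_R\|_{L^1}\to0$. Therefore

$$
\int\chi_R\operatorname{tr}A^{-1}\le\int(P^*\chi_R)\Delta V\longrightarrow d\int\chi.
$$

It follows that $\langle w\rangle_{B_R}\to0$.

*The chain spreads diffusively.* The Hessian bounds give $ce^{-C|y-\nabla U(x)|^2}\le e^{x\cdot y-U-V}\le C$. So the symmetric kernel of $Q$ is bounded above, and is bounded below for $|x-x'|\le1$.

We apply Nash's argument [N]. Fix $x$, let $p_n$ be the density of $Q^n(x,\cdot)$, and put $E_n=\|p_n\|_2^2\le C$. Since $0\le Q\le1$ on $L^2$ and $|\hat p_n|\le1$, for $0<r\le1$ we have

$$
E_n-E_{n+1}\ge\int p_n(p_n-Qp_n)\ge c\int\min\{1,|\xi|^2\}|\hat p_n|^2d\xi\ge cr^2(E_n-Cr^d).
$$

Choosing $r=cE_n^{1/d}$ gives $E_n-E_{n+1}\ge cE_n^{1+2/d}$. Hence $E_n\le Cn^{-d/2}$.

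Integration by parts gives $P(\nabla V)(x)=x$, so the chain is a martingale. Its increments have bounded variance. Thus $\int|x'-x|^2p_n(x')\,dx'\le Cn$, and for every $\lambda>0$,

$$
w(x)\le\int wp_n\le Cn^{-d/4}\|w\|_{L^2(B_{\lambda\sqrt n}(x))}+C\lambda^{-2}.
$$

Let $n\to\infty$ and then $\lambda\to\infty$. This gives $w(x)=0$. ∎

### 5.4 Proof of Proposition 9

Let $x_n\to x_\infty\in B_1$, and fix $r_0$ with $B_{10r_0}(x_\infty)\subset B_1$. With $\theta$ to be chosen, set

$$
r_j=r_0(\theta/4)^j,\qquad\sigma_j^2=\big(\|f_n-1\|_{C^\alpha}+\|g_n-1\|_{C^\alpha}\big)r_j^\alpha+\sqrt{\varepsilon_n}/r_j.
$$

For each large $n$ we construct quadratics $q_j$. Write

$$
M_j=D^2q_j,\qquad y_j=\nabla q_j(x_n),\qquad e_j=r_j^{-2}\langle|u_n-q_j|^2\rangle^{1/2}_{B_{r_j}(x_n)}.
$$

We require $\det M_j=f_n(x_n)/g_n(y_j)$. Start with $q_0=q_*+o(1)$ and $y_0=x_n$, so that $e_0=o(1)$.

Suppose $|M_j-I|\le\frac12$, $|y_j-x_\infty|\le r_0$, and $e_j+\sigma_j$ is small. Rescale by $(x_n,y_j,\frac12r_jM_j^{-1/2},\frac14r_j^2)$. This turns $q_j$ into $q_*$. By the determinant condition, both densities can be normalised to equal $1$ at the origin.

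Apply Lemma 11 with $\delta=C(e_j+\sigma_j)$ and undo the rescaling. We obtain a quadratic whose Hessian has determinant $\det M_j$. Call its gradient at $x_n$ $y_{j+1}$. To get $q_{j+1}$, multiply its second-order part at $x_n$ by $(g_n(y_j)/g_n(y_{j+1}))^{1/d}=1+O(\sigma_j^2)$. If $\theta=\theta(d)$ is small, then

$$
e_{j+1}\le\tfrac12e_j+C\sigma_j,\qquad|M_{j+1}-M_j|+r_j^{-1}|y_{j+1}-y_j|\le C(e_j+\sigma_j).
$$

The sum of $\sigma_j$ over all $j$ with $r_j\ge R\sqrt{\varepsilon_n}$ is at most $o(1)+CR^{-1/2}$. So, for $R$ large and then $n$ large, the construction continues through all these scales, with

$$
e_j+|M_j-I|\le o(1)+CR^{-1/2}.
$$

Let $U_n(\xi)=\varepsilon_n^{-1}\mathcal B_{u_n}(x_n+\sqrt{\varepsilon_n}\xi,x_n)$. The last of these scales gives, for every large $R$,

$$
\limsup_n\ \min_{\ell\text{ affine}}R^{-2}\langle|U_n-q_*-\ell|^2\rangle_{B_R}^{1/2}\le CR^{-1/2}.
$$

The $U_n$ are convex and vanish to first order at $0$. Hence a subsequence converges locally uniformly to a function $U=q_*+o(|\xi|^2)$. By Lemma 10(b), the convergence holds in $C^2_{\rm loc}$, and $U$ belongs to a Schrödinger pair with Lebesgue marginals. In particular $D^2u_n(x_n)\to D^2U(0)$, which is positive definite.

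This applies to every subsequence and every choice of $x_n$. So $D^2u_n$ and its inverse are bounded on compact subsets of $B_1$, uniformly for large $n$. Consequently every limit $U$ has two-sided Hessian bounds on all of $\mathbb R^d$. Lemma 12 gives $D^2U(0)=I$. ∎

## 6. Proofs of Theorems 5 and 2(b)

**Normalised sections.** In the setting of §3, let $S=S_h(x_0)$, and suppose $x_0+R(S-S)\subset X$ for some $R\ge1$. For $x\in S$, (2) and (10) give

$$
\mathcal B(2x_0-x,x_0)\le K\big(2^{1+K}\mathcal B(x_0,x)+\mathcal B(x,x_0)\big)\le Ch.
$$

So $-(S-x_0)\subset C(S-x_0)$. John's lemma then gives $L$ with $B_1\subset L^{-1}(S-x_0)\subset B_C$. By (10), the rescaled potential satisfies

$$
c|\xi|^{1+1/K}-1\le h^{-1}\mathcal B(x_0+L\xi,x_0)\le1+|\xi|^{1+K}\qquad(|\xi|\le R).\tag{16}
$$

Therefore any sequence of these potentials with $R\to\infty$ has a subsequence converging locally uniformly to a superlinear function.

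**Proof of Theorem 5.** The equations (1) hold almost everywhere. The logarithms of their right sides are convex and finite almost everywhere, hence finite everywhere. After a change on null sets, $(U,V)$ is thus a Schrödinger pair.

Normalise the sections $S_{h_n}(0)$, with $h_n\to\infty$, by matrices $L_n$. The rescaled pairs have parameters $1/h_n$ and constant densities $1$ and $\gamma_n$. By Lemma 10(c), a subsequence of the potentials converges to $\frac12\xi\cdot M\xi$, and $\gamma_n\det M\to1$.

Replace $L_n$ by $(\gamma_n\det M)^{1/(2d)}L_nM^{-1/2}$. Both densities can now be taken equal to $1$, and the limit is $q_*$. Proposition 9, applied on balls of any radius, gives

$$
h_n^{-1}L_n^TD^2U(L_n\xi)L_n\to I\quad\text{locally uniformly in }\xi.
$$

For fixed $x$, the points $L_n^{-1}x$ are bounded, because $x\in S_{h_n}(0)$ for large $n$. Thus $D^2U(x)=(1+o(1))h_nL_n^{-T}L_n^{-1}$ as quadratic forms. It follows that $D^2U$ is constant. A Gaussian integration in (1) gives $D^2V=(D^2U)^{-1}$ and $\det D^2U=1$. ∎

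**Proof of Theorem 2(b).** Applying §3 in both directions shows that $T_0:X\to Y$ is a homeomorphism. So it maps interior to interior, and $u_0$ is strictly convex.

Take $\varepsilon_n\le h_n\to0$ and $x_n\to x_\infty\in\operatorname{int}X$, and write $u_n=u_{\varepsilon_n}$. Since $u_n\to u_0$ in $C^1(X)$, the diameters of the sections $S_{h_n}(x_n)$ tend to zero. Normalise them as above. Then $L_n\to0$, and a subsequence of the potentials $U_n$ converges to a superlinear function $U$.

For a fixed large $R$ and all large $n$, $\nabla U_n(B_R)\supset B_1$. Equicontinuity of $\nabla u_n$ therefore gives $h_nL_n^{-T}\to0$. By continuity of $f$ and $g$, Lemma 10 applies with

$$
\gamma_n=\frac{h_n^d\,g(\nabla u_n(x_n))}{(\det L_n)^2f(x_n)}.
$$

Together with Theorem 5, it shows that $U$ is quadratic, say with Hessian $M$, and that $\gamma_n\det M\to1$.

First take $h_n=\varepsilon_n$. Then $U_n\to U$ in $C^2_{\rm loc}$. Since the sequences were arbitrary, this has two consequences:

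* $\det D^2u_\varepsilon\to f/(g\circ T_0)$ locally uniformly in $\operatorname{int}X$;
* the oscillation of $\log\Delta u_\varepsilon$ on $S_\varepsilon(x)$ tends to zero, locally uniformly in $x$.

For general $h_n\ge\varepsilon_n$, the first consequence gives $\det D^2U_n\to\det M$ locally uniformly. Also $D^2U_n\to M$ in distributions. The eigenvalues $\lambda_i$ of $M^{-1}D^2U_n$ therefore satisfy

$$
0\le\sum_i(\lambda_i-1-\log\lambda_i)\to0\quad\text{in }L^1_{\rm loc}.
$$

Hence $\max_i|\log\lambda_i|\to0$ in $L^1_{\rm loc}$. This quantity bounds the difference between $\log\Delta u_n(x_n+L_n\xi)$ and a constant. So the mean oscillation of $\log\Delta u_n$ on $S_{h_n}(x_n)$ tends to zero.

We have shown the following. Given $\eta>0$ and $X'\Subset X''\Subset\operatorname{int}X$, there is $h_*>0$ such that $\log\Delta u_\varepsilon$ has mean oscillation at most $\eta$ on $S_h(x)$ whenever $x\in X''$ and $\varepsilon,h\le h_*$. Decrease $h_*$ so that $S_{h_*}(x)\subset X''$ for $x\in X'$.

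By (2), the sections make $(X,dx)$ a space of homogeneous type, with constants depending only on $d,\Lambda$. The local John–Nirenberg inequality (see [CW] and [BB, Ch. 3]) applies to $F=\log\Delta u_\varepsilon$. For $S=S_{ch_*}(x)$ with $x\in X'$, it gives

$$
\big\langle\exp(c|F-\langle F\rangle_S|/\eta)\big\rangle_S\le C.
$$

With $\eta=c/p$, Jensen's inequality yields $\langle(\Delta u_\varepsilon)^p\rangle_S\le C\langle\Delta u_\varepsilon\rangle_S^p$.

Each such $S$ contains a ball about $x$ of radius independent of $\varepsilon$, and $\int_X\Delta u_\varepsilon\le C$. A finite cover finishes the proof for $\varepsilon\le h_*$. For larger $\varepsilon$, use $|D^2u_\varepsilon|\le\operatorname{diam}(Y)^2/\varepsilon$. ∎

## 7. Proof of Theorem 3

**Lemma 13.** *For every $\tau>0$ there are $\delta,C_\tau>0$, depending also on $d,s,\Lambda$, with the following property. Suppose $0\le f,g\le\Lambda$, $u(0)=0$, $\nabla u(0)=0$, and each of*

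$$
\varepsilon,\qquad\|D^2u-I\|_{L^\infty(B_2)},\qquad\|f-1\|_{C^s(B_2)},\qquad\|g-1\|_{C^s(B_2)}
$$

*is at most $\delta$. Then $\|D^2u\|_{C^s(B_{1/4})}\le\tau\|D^2u\|_{C^s(B_1)}+C_\tau$.*

*Proof.* Let $N=1+\|D^2u\|_{C^s(B_1)}$. Take a cutoff $\chi$ supported in $B_1$ and equal to $1$ on $B_{3/4}$. Set

$$
a=\chi(u-q_*),\quad\hat u=q_*+a,\quad F=1+\chi(f-1),\quad G=1+\chi(g\circ\nabla u-1).
$$

Let $W=(D^2\hat u,F,G)$ and $W^0=(I,1,1)$. The standard product and composition estimates give, on $\mathbb R^d$,

$$
\|W-W^0\|_\infty\le C\delta,\qquad\|W-W^0\|_{C^s}\le CN,\qquad\|F-1\|_{C^s}+\|G-1\|_{C^s}\le C\delta N.\tag{17}
$$

**Step 1: a closed equation for $u$.** Define

$$
k(x,x')=\frac{e^{-\mathcal B_{\hat u}(x,x')/\varepsilon}\,G(x')\det D^2\hat u(x')}{\int e^{-\mathcal B_{\hat u}(x'',x')/\varepsilon}F(x'')\,dx''}.
$$

If $(\hat u,F,G)$ is replaced by $(u,f,g\circ\nabla u)$, this is exactly the density of $\pi_x$ in the coordinate $y=\nabla u(x')$. To see this, eliminate $v$ using (1).

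For $x\in B_{1/2}$ and $|x'-x|\le\frac18$, the two kernels have the same numerator. Their denominators agree up to a factor $1+O(\varepsilon^\infty)$. Indeed, for $|x''-x'|\ge\frac18$, convexity bounds both divergences below by $c|x''-x'|$.

The region $|x'-x|>\frac18$ contributes $O(\varepsilon^\infty)$ to the moments of either kernel. For $k$ this follows from Gaussian decay. For $\pi_x$ it follows from (3), since $\nabla u(B_{1/8}(x))\supset B_{1/16}(\nabla u(x))$. So, on $B_{1/2}$,

$$
\begin{aligned}
J_0(x)&:=\int k(x,x')\,dx'=1+O(\varepsilon^\infty),\\
J_3(x)&:=\varepsilon^{-3/2}\int\big(\nabla\hat u(x')-\nabla\hat u(x)\big)^{\otimes3}k(x,x')\,dx'=\sqrt\varepsilon D^3a(x)+O(\varepsilon^\infty).
\end{aligned}\tag{18}
$$

In these integrals, $x$ enters only through $x$, $\hat u(x)$ and $\nabla\hat u(x)$. By (3), every derivative of the errors is therefore bounded by a power of $1/\varepsilon$. By interpolation, (18) holds in $C^s(B_{1/2})$.

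**Step 2: linearisation, uniformly in $\varepsilon$.** Substitute $x'=x+\sqrt\varepsilon z$ and $x''=x+\sqrt\varepsilon z'$. Express $\mathcal B_{\hat u}$ and $\nabla\hat u(x')-\nabla\hat u(x)$ as integrals of $D^2\hat u$ along segments. This gives

$$
J_i(x)=\Psi_i\big(W(x+\sqrt\varepsilon\,\cdot)\big)\qquad(i=0,3).
$$

Here $\Psi_i$ does not depend on $\varepsilon$, and is defined near $W^0$ in the Banach space $\mathcal E$ of bounded continuous triples.

The same formulas define bounded holomorphic maps on a small complex ball about $W^0$. Indeed, the integrands have Gaussian majorants, and the denominators stay near $(2\pi)^{d/2}$. So every derivative of $\Psi_i$ is bounded on a smaller ball.

By (17), the $\mathcal E$-valued map $\omega(x)=W(x+\sqrt\varepsilon\,\cdot)-W^0$ satisfies $\|\omega\|_{C^t}\le C\delta^{1-t/s}N^{t/s}$ for $0\le t\le s$. The chain rule gives

$$
\|J_3\|_{C^s}\le CN,\qquad\|J_0-1-D\Psi_0(W^0)\omega\|_{C^s}\le C\delta N.
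$$

The factor $\delta$ appears because the second expression is at least quadratic in $\omega$.

Let $H=e^{\varepsilon\Delta/2}$. The contributions to $D\Psi_0(W^0)\omega$ are as follows.

* The exponential in the numerator gives $(Ha-a)/\varepsilon-H\Delta a$.
* The factor $G\det D^2\hat u$ gives $H(G-1)+H\Delta a$.
* The denominator gives $(H^2a-Ha)/\varepsilon-H^2(F-1)$.

Their sum is $\mathcal La+H(G-1)-H^2(F-1)$, where $\mathcal L=(e^{\varepsilon\Delta}-1)/\varepsilon$. With (17) and (18), this gives

$$
\|\mathcal La\|_{C^s(B_{1/2})}\le C(\delta N+1),\qquad\|\sqrt\varepsilon D^3a\|_{C^s(B_{1/2})}\le CN.\tag{19}
$$

Both functions are also bounded by $C$ on $\mathbb R^d$. This follows from $\mathcal La=\int_0^1e^{t\varepsilon\Delta}\Delta a\,dt$ and from (3).

**Step 3: inversion.** The first bound in (19) controls frequencies up to a large multiple of $\varepsilon^{-1/2}$. The second controls the rest.

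For a Schwartz function $\phi$, put $\phi_j=2^{jd}\phi(2^j\cdot)$. Suppose $\phi$ ranges over a bounded set of Schwartz functions with all moments zero. Then Taylor's formula gives, for bounded $w$,

$$
|\phi_j*w|\le C2^{-js}\big(\|w\|_{C^s(B_{1/2})}+\|w\|_\infty\big)\quad\text{on }B_{1/3}.
$$

Let $\Pi_j$, $j\ge1$, be Littlewood–Paley projections with symbols $\psi(2^{-j}\xi)$, where $\psi$ is supported in an annulus. Fix $\lambda\ge1$ and a multi-index $\beta$ with $|\beta|\le s+1$. Put $t=4^j\varepsilon$.

If $t\le\lambda^2$, write $2^{-j|\beta|}\partial^\beta\Pi_jD^2a=\phi_j*\mathcal La$, where

$$
\hat\phi(\xi)=(i\xi)^\beta\psi(\xi)\,\frac{t\,\xi\otimes\xi}{1-e^{-t|\xi|^2}}.
$$

These kernels form a bounded set of Schwartz functions, with bounds depending on $\lambda$.

If $t>\lambda^2$, write the same function as $t^{-1/2}\sum_l\phi^l_j*(\sqrt\varepsilon\,\partial_lD^2a)$, where $\hat\phi^l(\xi)=-i\xi_l(i\xi)^\beta\psi(\xi)/|\xi|^2$.

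In both cases, (19) gives

$$
|\partial^\beta\Pi_jD^2a|\le2^{j(|\beta|-s)}\big[C_\lambda(\delta N+1)+CN/\lambda\big]\quad\text{on }B_{1/3}.
$$

The remaining low-frequency part is controlled by $\|D^2a\|_\infty$. Since $s\notin\mathbb N$, dyadic summation yields

$$
\|D^2u\|_{C^s(B_{1/4})}\le C_\lambda(\delta N+1)+CN/\lambda.
$$

Choose $\lambda$ large and then $\delta$ small. ∎

**Proof of Theorem 3.** Fix a small $\tau=\tau(d,s)$, and let $\delta\le\frac12$ be given by Lemma 13. By Jensen's and Poincaré's inequalities, $\|u-q_*\|_{L^2(B_1)}^2\le C\delta_0$ after adding a constant to $u$. If $\delta_0$ is small, convexity and Proposition 9 give

$$
|\nabla u-x|\le\tfrac18,\qquad|D^2u-I|\le\delta\qquad\text{on }B_{7/8}.
$$

We finish with the usual absorption argument [Si]. Let $[\cdot]_s$ be the top-order Hölder seminorm, and put

$$
\Theta=\sup\big\{r^s[D^2u]_{s;B_{r/4}(x)}:B_{2r}(x)\subset B_{3/4}\big\}.
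$$

This is finite because $u$ is smooth.

For a ball with $\varepsilon>\delta r^2$, (3) bounds the quantity in braces by $C\delta^{-s/2}$. Otherwise, rescale by $(x,\nabla u(x),rI,r^2)$ and apply Lemma 13. Covering $B_r(x)$ by balls of radius $r/8$ and interpolating, we get the bound $C(d,s)\tau(\Theta+1)+C_\tau$.

With $\tau$ small, these two cases give $\Theta\le\frac12\Theta+C$. A finite cover of $B_{1/2}$ and interpolation complete the proof. ∎

## 8. Proof of Corollary 4

For $\varepsilon$ bounded away from zero, all derivative bounds follow from boundedness of the supports. So we consider only small $\varepsilon$.

**(a) and (b).** Call $x_0\in\Omega$ *good* if $u_0$ has a second-order Taylor expansion at $x_0$, $T_0x_0\in\Omega'$, and $\det D^2u_0(x_0)=f(x_0)/g(T_0x_0)$. Almost every point is good, by Alexandrov's theorem and McCann's Jacobian identity [M]. For convex domains every point is good, by Caffarelli's interior regularity theorem [C1, C2].

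At a good point, rescale by $(x_0,T_0x_0,rD^2u_0(x_0)^{-1/2},r^2)$, and normalise both densities to equal $1$ at the origin. As $r\to0$, the densities tend to $1$ in $C^s(B_1)$, and the rescaled Brenier map tends to the identity in $L^2(B_1)$.

The entropic plans converge weakly to the optimal plan [L]. So, for a small fixed $r$, Theorem 3 applies for all sufficiently small $\varepsilon$. This gives uniform $C^{1+s}$ bounds on $T_\varepsilon$ near $x_0$. Weak convergence of the plans identifies the limit as $T_0$, and compactness gives convergence in $C^{1+s'}$. Let $\Omega_0$ be the union of these neighbourhoods.

**(c).** By [C4, U], $T_0:\overline\Omega\to\overline{\Omega'}$ is a smooth diffeomorphism. Let $w=u_\varepsilon-u_0$, normalised to have mean zero.

*A weak estimate.* Here $\Gamma_0(x,y)\ge c|y-T_0x|^2$, so (11) gives $\int|y-T_0x|^2d\pi\le C\varepsilon$. Expanding the identity $\int(\zeta(y)-\zeta(T_0x))\,d\pi=0$ yields

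$$
\Big|\int_\Omega\nabla\zeta(T_0)\cdot\nabla w\,f\,dx\Big|\le C\varepsilon\|\zeta\|_{C^2}.
$$

Given $\phi$, solve $-\operatorname{div}(f(D^2u_0)^{-1}\nabla z)=\phi-\langle\phi\rangle_\Omega$ with zero conormal derivative and zero mean. Take $\zeta=z\circ T_0^{-1}$. Linear Schauder theory gives

$$
\Big|\int_\Omega w\phi\Big|\le C\varepsilon\|\phi\|_{C^1}.\tag{20}
$$

*An interior equation.* By (b), $\nabla u_\varepsilon$ and $\nabla v_\varepsilon$ converge in $C^\infty_{\rm loc}$. So the push-forward densities $\rho=(T_\varepsilon)_\#f$ and $\rho_{ij}=(T_\varepsilon)_\#(f\partial_{ij}u_\varepsilon)$ are bounded in $C^\infty_{\rm loc}(\Omega')$ as $\varepsilon\to0$.

For $\zeta$ supported in a fixed compact subset of $\Omega'$, Taylor expansion about $T_\varepsilon x$ and (3) give

$$
\int\zeta g=\int\zeta\rho+\frac\varepsilon2\sum_{i,j}\int\partial_{ij}\zeta\,\rho_{ij}+O(\varepsilon^{3/2}\|\zeta\|_{C^3}).
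$$

Points $x$ near $\partial\Omega$ contribute only $O(\varepsilon^\infty)\|\zeta\|_\infty$, by (3) applied to $\pi^y$. The remainder is thus $O(\varepsilon^{3/2})$ in a negative Sobolev norm, and it is bounded in every $C^k_{\rm loc}$. By interpolation,

$$
g-\rho=\frac\varepsilon2\sum_{i,j}\partial_{ij}\rho_{ij}+o(\varepsilon)\quad\text{in }C^\infty_{\rm loc}(\Omega').\tag{21}
$$

Hence $g(\nabla u_\varepsilon)\det D^2u_\varepsilon=f+O(\varepsilon)$ in $C^\infty_{\rm loc}(\Omega)$.

Subtract the Monge–Ampère equation for $u_0$. Then $w$ solves a linear, locally uniformly elliptic equation. Its coefficients are bounded in $C^\infty_{\rm loc}$ and its right side is $O(\varepsilon)$ in $C^\infty_{\rm loc}$. Interior elliptic estimates, with the negative-norm bound (20), give $w=O(\varepsilon)$ in $C^\infty_{\rm loc}$.

*Optimality.* Take $f=g$, so that $T_0$ is the identity and $\rho_{ij}\to f\delta_{ij}$. If $T_\varepsilon-T_0=o(\varepsilon)$ locally uniformly, then $g-\rho=o(\varepsilon)$ in distributions. By (21), this forces $\Delta f=0$. So the rate is sharp whenever $f=g$ is not harmonic. ∎
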